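\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sxs}{S^2\!\times\!S^2}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}

\title{Genus many stabilizations are enough to close up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, beyond a threshold depending only on the boundary, stabilization problems for simply-connected 4-manifolds with boundary are the same as those for closed 4-manifolds. Suppose that the boundary is a homology sphere of Heegaard genus $g$ bounding a contractible manifold with standard double. Then exotic smooth structures, closed surfaces with simply-connected complement, and diffeomorphisms that survive $n\ge g$ stabilizations still do so after capping off. For other homology spheres the same holds up to an additive constant. It follows that every cork with standard doubles dissolves after $g$ stabilizations, and after two if its boundary is a connected sum of Seifert fibered spaces.
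\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By a theorem of Wall \cite{wall}, homeomorphic closed simply-connected 4-manifolds become diffeomorphic after enough \emph{stabilizations}, that is, connected sums with $\sxs$. The central question is whether one always suffices. There are parallel questions for diffeomorphisms, where Lin \cite{lin} showed that it does not, and for knotted surfaces. For homologous connected surfaces of equal genus with simply-connected complements, one stabilization suffices unless the homology class is characteristic \cite{akmrs}.

The counterexamples for manifolds and surfaces rely on a boundary. Kang \cite{kang} found contractible 4-manifolds that survive one stabilization, and Lin--Mukherjee \cite{lin-mukherjee} found disconnected surfaces with boundary that do so. Hayden--Kang--Mukherjee \cite{hkm} then found closed 2-spheres that survive one stabilization of an ambient manifold with boundary. They proposed this as a step towards closed ambient manifolds, where examples have been lacking (see \cite{malech,zhang}, and \cite{akhmedov-park} for a conditional announcement). The difficulty is that capping off the boundary can destroy the exotic behavior, and one has had no control over when this happens.

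We prove that it cannot happen once the example survives sufficiently many stabilizations, where the number needed is read off from the boundary alone. Throughout, manifolds are smooth, compact and oriented, diffeomorphisms preserve orientation, and $M^{(n)}$ denotes $M\,\#\,n(\sxs)$.

Let $Y$ be an integer homology 3-sphere. Its \emph{width} $w(Y)$, defined in \S\ref{sec:width}, is at most its Heegaard genus, and is at most $2$ if $Y$ is a connected sum of Seifert fibered spaces. A \emph{standard filling of rank $k$} is a simply-connected 4-manifold $W$ with $\partial W=Y$ and $W\cup_Y-W\cong (S^4)^{(k)}$. Every $Y$ has one, since $Y$ bounds a 2-handlebody with even framings \cite{kaplan}. Mazur manifolds are standard fillings of rank $0$. Having fixed $W$, we close up any 4-manifold $X$ with boundary $Y$ by setting
\[
\wh X=X\cup_Y-W .
\]

\begin{theorem}\label{thm:main}
Let $W$ be a standard filling of rank $k$ of a homology sphere $Y$, let $n\ge w(Y)$, and let $X$ and $X'$ be simply-connected 4-manifolds with boundary $Y$.
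\begin{enumerate}
\item[(a)] If $\wh X$ and $\wh X'$ are diffeomorphic after $n$ stabilizations, then $X$ and $X'$ are diffeomorphic rel boundary after $n+k$ stabilizations.
\item[(b)] Let $\Sigma$ and $\Sigma'$ be closed connected oriented surfaces in $X$ with simply-connected complements. If they are isotopic in $\wh X^{(n)}$, then they are isotopic in $X^{(n+k)}$.
\item[(c)] Let $f$ be a diffeomorphism of $X$ that is the identity near $Y$. If its extension by the identity to $\wh X^{(n)}$ is isotopic to the identity relative to a ball in $-W$, then $f$ is isotopic to the identity rel boundary on $X^{(n+k)}$.
\end{enumerate}
\end{theorem}

When $k=0$ the converses are immediate, so all three statements are equivalences. Read in one direction, the theorem gives upper bounds.

\begin{corollary}\label{cor:corks}
Let $W$ and $W'$ be contractible 4-manifolds with boundary $Y$ such that $W\cup-W\cong S^4\cong W'\cup-W$. Then $W$ and $W'$ are diffeomorphic rel boundary after $w(Y)$ stabilizations.
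\end{corollary}

The bound does not depend on the handle structures of $W$ and $W'$. By Matveyev's form of the cork theorem \cite{matveyev}, any two homeomorphic closed simply-connected 4-manifolds differ by exchanging such a pair. Thus the number of stabilizations in Wall's theorem is at most the Heegaard genus of the boundary of the cork.

Read in the other direction, the theorem turns examples with boundary into closed ones. We spell this out for the spheres of \cite{hkm}. Let $Z_K$ be obtained from $B^4$ by attaching a $0$-framed 2-handle along a knot $K$ and a $(-1)$-framed 2-handle along its meridian. Each slice disk $D$ for $K$ gives a sphere $S_D\subset Z_K$.

\begin{corollary}\label{cor:spheres}
Let $K$ be a ribbon knot of tunnel number $t$. There is an embedding $Z_K\subset\CP^2\#\overline{\CP}{}^2$ with the following property. For all slice disks $D,D'$ and all $n>t$, the spheres $S_D$ and $S_{D'}$ are isotopic after $n$ stabilizations of $Z_K$ if and only if they are isotopic after $n$ stabilizations of $\CP^2\#\overline{\CP}{}^2$.
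\end{corollary}

\begin{corollary}\label{cor:diffeos}
Let $W$ be a contractible 4-manifold with boundary $Y$ and double $S^4$, and let $f$ be a diffeomorphism of $W$ that is the identity near $Y$. After $w(Y)$ stabilizations, $f$ is isotopic rel boundary to a diffeomorphism supported in a 4-ball. If $f$ survives $n\ge w(Y)$ stabilizations, then so does the diffeomorphism $f\cup\id$ of $S^4$.
\end{corollary}

Finally, no fixed boundary makes the question of a uniform bound any easier.

\begin{corollary}\label{cor:uniform}
Fix a homology sphere $Y$. There is a uniform bound in Wall's theorem for closed simply-connected 4-manifolds if and only if there is a uniform bound on the number of stabilizations needed to make simply-connected fillings of $Y$ diffeomorphic rel boundary, among pairs that are homeomorphic rel boundary.
\end{corollary}

\begin{remark}
\textbf{(a)} We do not settle Wall's question, and we do not produce an unconditional closed counterexample. The examples of \cite{kang,hkm} are shown there to survive one stabilization, and their boundaries have width at least two. Some threshold is necessary: the conclusion of Corollary~\ref{cor:corks} fails with no stabilizations for any of Matveyev's pairs relating non-diffeomorphic closed manifolds.

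\textbf{(b)} Kang--Park--Taniguchi \cite{kpt} have announced a boundary Dehn twist of a contractible manifold that survives two stabilizations. For any such twist on a Mazur manifold with Seifert fibered boundary, Corollary~\ref{cor:diffeos} gives a diffeomorphism of $S^4$ that survives two stabilizations. We have not been able to verify their argument, in particular its passage from an isotopy to a homotopy coherent group action. We therefore record this only as an implication, and nothing below depends on it.

\textbf{(c)} The proof uses the product of $Y$ with a saddle. This cobordism is familiar from cut-and-paste relations \cite{kkno} and from Floer's excision argument. Trading 5-dimensional handles for $\sxs$ summands goes back to Wall \cite{wall}, and was applied to fiber sums by Mandelbaum \cite{mandelbaum} and to logarithmic transforms by Baykur--Sunukjian \cite{baykur-sunukjian}. We add two things. All levels of the cobordism are simply-connected, so that summands can be reused, and the resulting diffeomorphism respects surfaces and mapping classes up to isotopy.
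\end{remark}

\section{Three topological preliminaries}\label{sec:background}

\subsection{Width}\label{sec:width}
Consider Morse functions $h\colon Y\to\mathbb R$ with distinct critical values whose nonempty regular level sets are all connected. Such a function has one minimum and one maximum. Passing a critical point of index one raises the genus of the level set by one, and passing a critical point of index two lowers it by one. We define $w(Y)$ to be the minimum, over all such $h$, of the largest genus of a regular level set. This is a coarse variant of the width of Scharlemann--Thompson \cite{scharlemann-thompson}.

A Heegaard splitting of genus $g$ shows that $w(Y)\le g$. Stacking two Morse functions shows that $w(Y_1\#Y_2)\le\max\{w(Y_1),w(Y_2)\}$.

If $Y$ is Seifert fibered, then $w(Y)\le2$, whatever the number of singular fibers. Indeed, the base is a sphere. Let $N_j$ be the preimage of a disk containing $j$ cone points, so that $N_1$ is a solid torus and $\partial N_j$ is a torus. We obtain $N_{j+1}$ from $N_j$ by attaching a 1-handle, which runs along the next singular fiber, and then a 2-handle, which completes a vertical annulus joining that fiber to $N_j$. The last solid torus consists of a 2-handle and a 3-handle.

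\subsection{Surgery along a circle}\label{sec:circle}
Let $M$ be a simply-connected 4-manifold. A loop of embedded circles in $M$ sweeps out a torus, and the homology class of this torus defines a homomorphism
\begin{equation}\label{eq:dax}
\pi_1\Emb(S^1,M)\longrightarrow H_2(M).
\end{equation}
This is an isomorphism. By Dax theory, the map from $\pi_1\Emb(S^1,M)$ to the fundamental group of the space of immersions is onto, and its kernel is a quotient of $\Z[\pi_1M\setminus\{1\}]=0$; see \cite{kosanovic}. The space of immersions is equivalent to the free loop space of the unit tangent bundle, whose fundamental group is $\pi_2(M)=H_2(M)$.

Let $\mathcal E$ be the space of orientation-preserving embeddings of $S^1\times D^3$ in the interior of $M$. For $e\in\mathcal E$, let $M_e$ be the result of replacing the image of $e$ by $D^2\times S^2$. A path $p$ in $\mathcal E$ from $e$ to $e_0$ extends to an ambient isotopy rel boundary, whose final map induces a diffeomorphism
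\[
\Phi_p\colon M_e\to M_{e_0}.
\]
The isotopy class of $\Phi_p$ rel boundary depends only on the homotopy class of $p$, and concatenation of paths corresponds to composition. Write $A_p$ for the annulus swept out by the core circles along $p$.

\begin{lemma}\label{lem:paths}
If $p$ and $p'$ are paths from $e$ to $e_0$ with $[A_p-A_{p'}]=0$ in $H_2(M)$, then $\Phi_p$ and $\Phi_{p'}$ are isotopic rel boundary.
\end{lemma}

\begin{proof}
By \eqref{eq:dax}, the loop formed by $p$ and $p'$ is homotopic into a fiber of the fibration $\mathcal E\to\Emb(S^1,M)$. This fiber is equivalent to $\Map(S^1,SO(3))$. Its fundamental group is $\Z/2$, generated by a full rotation $R_s$, $s\in[0,1]$, of the $D^3$ factor. The corresponding diffeomorphism of $M_{e_0}$ is supported in a collar of $\partial(D^2\times S^2)$, where it has the form $(\theta,v,s)\mapsto(\theta,R_sv,s)$. The rotations $R_s$ extend over $D^2\times S^2$, so this diffeomorphism is isotopic to the identity.
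\end{proof}

Surgery along a circle in $M$ adds an $S^2$-bundle over $S^2$ as a summand. The next lemma shows that this identification can be made compatible with surfaces and diffeomorphisms lying behind a homology sphere, even though the null-homotopy of the circle may have to cross them.

\begin{lemma}\label{lem:step}
Let $X\subset M$ be a codimension-zero submanifold bounded by a homology sphere, and let $e\in\mathcal E$ be disjoint from $X$. Let $\Sigma\subset\operatorname{int}X$ be either empty or a closed connected oriented surface. Suppose that $M\setminus\Sigma$ is simply-connected, and that $M\setminus\Sigma$ and $M_e\setminus\Sigma$ are both spin or both non-spin. Form $M^{(1)}$ using a ball $B$ disjoint from $X$ and $e$. Then there is a diffeomorphism $\Phi\colon M_e\to M^{(1)}$, equal to the identity on $\partial M$ and on $\Sigma$, with the following properties.
\begin{enumerate}
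\item[(i)] Let $\Sigma'\subset\operatorname{int}X$ be a closed connected oriented surface that is homologous to $\Sigma$ in $X$ and has $M\setminus\Sigma'$ simply-connected. Then $\Phi(\Sigma')$ is isotopic to $\Sigma'$.
\item[(ii)] Let $f$ be a diffeomorphism supported in $\operatorname{int}X$ that acts trivially on $H_2(X)$, extended by the identity to $M_e$ and to $M^{(1)}$. Then $\Phi f\Phi^{-1}$ is isotopic to $f$ rel boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_0$ be the standard framed circle in $B$ with $M_{e_0}=M^{(1)}$. Since $M\setminus\Sigma$ is simply-connected, we can isotope the core of $e$ to the core of $e_0$ in $M\setminus\Sigma$. The framing arrives either as that of $e_0$ or as the other one, for which surgery adds the twisted $S^2$-bundle. If $M_e\setminus\Sigma$ is spin, the second case cannot occur. Otherwise $M\setminus\Sigma$ is non-spin, and we can change the framing by dragging the circle over a sphere in $M\setminus\Sigma$ on which $w_2$ is nonzero (cf.\ \cite[\S5.2]{gompf-stipsicz}). In both cases we obtain a path $p$ from $e$ to $e_0$ that avoids $\Sigma$. Put $\Phi=\Phi_p$, using an ambient isotopy supported away from $\Sigma$.

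For (i), choose any path of embedded circles in $M\setminus\Sigma'$ from the core of $e$ to the core of $e_0$, and let $A$ be the annulus it sweeps out. The cycle $\Sigma-\Sigma'$ bounds a 3-chain in $X$, and this chain misses $\partial A_p$. Hence
\[
[A_p-A]\cdot\Sigma'=A_p\cdot\Sigma'=A_p\cdot\Sigma=0.
\]
As $\Sigma'$ is connected, it follows that $[A_p-A]$ lies in the image of $H_2(M\setminus\Sigma')$. By the surjectivity of \eqref{eq:dax} for the exterior of $\Sigma'$, we may change the chosen path by a loop in $M\setminus\Sigma'$ so that $[A_p-A]=0$. By the injectivity of \eqref{eq:dax} for $M$, the new path is homotopic to the path of cores of $p$. In particular, it carries the framing of $e$ to that of $e_0$. It therefore lifts to a path $p'$ from $e$ to $e_0$ that avoids $\Sigma'$. We may take $\Phi_{p'}$ to fix $\Sigma'$, and $\Phi_p$ is isotopic to $\Phi_{p'}$ by Lemma~\ref{lem:paths}. This proves (i).

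For (ii), note that $f$ fixes $e$ and $e_0$. So $f\circ p$ is another path from $e$ to $e_0$, and we may take $\Phi_{f\circ p}=f\,\Phi_p f^{-1}$. Make $A_p$ transverse to $\partial X$. Since $H_1(\partial X)=0$, we can complete $A_p\cap X$ to a cycle $z$ in $X$ by adding a chain in $\partial X$. Then
\[
[A_{f\circ p}-A_p]=f_*[z]-[z]=0.
\]
By Lemma~\ref{lem:paths}, $f\,\Phi_pf^{-1}$ is isotopic to $\Phi_p$ rel boundary, which proves (ii).
\end{proof}

\subsection{The saddle cobordism}\label{sec:saddle}
Fix $Y$, $W$ and $X$ as in Theorem~\ref{thm:main}. We construct a cobordism rel boundary from $X\sqcup(W\cup-W)$ to $W\sqcup\wh X$. It is assembled from the four pieces
\[
A_1=Y\times[0,1],\qquad A_2=-W,\qquad B_1=X,\qquad B_2=W .
\]
We glue $A_1$ along its boundary component $-Y$. Its other boundary component remains free throughout.

Let $O$ be an octagon whose sides are, in cyclic order,
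\[
a_1,\ \text{bottom},\ b_1,\ \text{top},\ a_2,\ \text{bottom},\ b_2,\ \text{top}.
\]
Choose a Morse function $q\colon O\to[0,1]$ that equals $0$ on the bottom sides, equals $1$ on the top sides, identifies each of $a_i$ and $b_i$ with $[0,1]$, and has a single critical point, a saddle $o$ with $q(o)=\frac12$. Let $C$ be obtained from $Y\times O$ by attaching $A_i\times[0,1]$ along $Y\times a_i$ and $B_i\times[0,1]$ along $Y\times b_i$. This is an oriented cobordism from
\[
(A_1\cup B_1)\sqcup(A_2\cup B_2)=X\sqcup(W\cup-W)
\quad\text{to}\quad
(A_1\cup B_2)\sqcup(A_2\cup B_1)=W\sqcup\wh X .
\]

Let $h$ be a Morse function on $Y$ realizing $w(Y)$, and let $\rho$ be a bump function on the interior of $O$ that equals $1$ near $o$. For small $\epsilon>0$, define $F\colon C\to[0,1]$ by
\[
F(y,u)=q(u)+\epsilon\rho(u)h(y)\qquad\text{on }Y\times O,
\]
and by projection to $[0,1]$ on the four attached pieces. Away from $o$ the derivative of $q$ is bounded below, so the critical points of $F$ are exactly the points $(y,o)$ with $y$ a critical point of $h$. Such a point is nondegenerate, has index $\operatorname{ind}(y)+1$, and has critical value $\frac12+\epsilon h(y)$.

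For a regular value $c$ of $h$ between its minimum and maximum, set
\[
M_c=F^{-1}(\tfrac12+\epsilon c),
\]
and let $g_c$ be the genus of $h^{-1}(c)$. Each $M_c$ contains a copy of each of the four pieces. Let $\Sigma\subset\operatorname{int}X$ be either empty or a closed surface with simply-connected complement.

\begin{lemma}\label{lem:levels}
Each $M_c$ and each $M_c\setminus\Sigma$ is connected and simply-connected. Moreover, $M_c\setminus\Sigma$ is spin if and only if $X\setminus\Sigma$ is spin.
\end{lemma}

\begin{proof}
Let $L=M_c\cap(Y\times O)$, and consider the projection $L\to Y$. The fiber over $y$ is a level set of a function on $O$ with a single saddle. If $h(y)>c$, it consists of two arcs, joining $a_1$ to $b_1$ and $a_2$ to $b_2$. If $h(y)<c$, it consists of two arcs, joining $a_1$ to $b_2$ and $a_2$ to $b_1$. If $h(y)=c$, it is a cross meeting all four of these sides.

Collapse each component of each fiber to a point, and let $\overline M$ be the resulting quotient of $M_c$. The quotient map is a map of compact polyhedra whose point preimages are trees, so it induces isomorphisms on $\pi_0$ and $\pi_1$ \cite{smale}.

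Every arc meets exactly one of $b_1$ and $b_2$, and every cross meets both. Thus $\overline M$ contains the union of $B_1$ and $B_2$ along the surface $h^{-1}(c)$, and $\overline M$ is obtained from this union by attaching $A_1$ and $A_2$, each along a copy of $Y$. Since $B_1$ and $B_2$ are simply-connected and $h^{-1}(c)$ is connected, their union is simply-connected. For $i=1,2$, the map $\pi_1(Y)\to\pi_1(A_i)$ is onto, so $\overline M$ is simply-connected by van Kampen's theorem. The same argument, with $B_1$ replaced by the exterior of $\Sigma$, applies to $M_c\setminus\Sigma$.

If $X\setminus\Sigma$ is not spin, then neither is $M_c\setminus\Sigma$, which contains it. Suppose that $X\setminus\Sigma$ is spin. The filling $W$ is spin because its double is, and $Y$ has a unique spin structure. So the spin structures on the five pieces of $C\setminus(\Sigma\times[0,1])$ fit together, and $M_c\setminus\Sigma$ is spin.
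\end{proof}

\section{Proofs of the theorem and its corollaries}

The main step is to move the boundary of $X$ onto the fixed filling $W$. In the following statement, all connected sums are formed away from the copy of $X$ on each side, after adding a collar to $X$ on the left.

\begin{proposition}\label{prop:exchange}
Let $n\ge w(Y)$, and let $\Sigma\subset\operatorname{int}X$ be either empty or a closed connected oriented surface with simply-connected complement. There is a diffeomorphism rel boundary
\[
\Psi\colon X^{(n+k)}\longrightarrow W\,\#\,\wh X^{(n)}
\]
that is the identity on $\Sigma$ and has the following properties.
\begin{enumerate}
\item[(i)] If $\Sigma'\subset\operatorname{int}X$ is a closed connected oriented surface with simply-connected complement that is homologous to $\Sigma$, then $\Psi(\Sigma')$ is isotopic to $\Sigma'$.
\item[(ii)] If $f$ is supported in $\operatorname{int}X$ and acts trivially on $H_2(X)$, then $\Psi f\Psi^{-1}$ is isotopic to $f$ rel boundary.
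\end{enumerate}
\end{proposition}

\begin{proof}
For each regular value $c$ as in \S\ref{sec:saddle}, we have $g_c\le w(Y)\le n$. We may therefore form
\[
N_c=M_c\,\#\,(n-g_c)(\sxs),
\]
with the sums taken in $A_1$.

The first critical point of $F$ has index one. The level just above it is connected by Lemma~\ref{lem:levels}, so it is the connected sum of the two bottom components. Thus, for $c$ just above the minimum of $h$, we have $g_c=0$ and
\[
N_c=X\,\#\,(W\cup-W)\,\#\,n(\sxs)=X^{(n+k)}.
\]
Dually, for $c$ just below the maximum of $h$, we have $N_c=W\#\wh X^{(n)}$.

It remains to compare $N_c$ and $N_{c'}$ when $c$ and $c'$ are separated by one critical value of $h$ of index one or two. Label them so that $g_{c'}=g_c+1$. Then $M_{c'}$ is obtained from $M_c$ by surgery along a framed circle $e$ in $Y\times O$. This circle is the attaching circle of a 2-handle if $c<c'$, and the belt circle of a 3-handle if $c>c'$. In particular it is disjoint from the four pieces. Put
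\[
M=M_c\,\#\,(n-g_{c'})(\sxs),
\]
so that $M_e=N_{c'}$ and $M^{(1)}=N_c$.

By Lemma~\ref{lem:levels}, the complements $M\setminus\Sigma$ and $M\setminus\Sigma'$ are simply-connected, and $M\setminus\Sigma$ is spin exactly when $M_e\setminus\Sigma$ is. Lemma~\ref{lem:step} therefore gives a diffeomorphism $N_{c'}\to N_c$ that fixes the boundary and $\Sigma$ and satisfies (i) and (ii). These properties are preserved under inverses and composition. Composing over all critical points gives $\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (a), a diffeomorphism $\wh X^{(n)}\to\wh X'^{(n)}$ may be isotoped to match the balls used for the connected sum with $W$. Applying Proposition~\ref{prop:exchange} to $X$ and to $X'$ gives diffeomorphisms rel boundary
\[
X^{(n+k)}\cong W\#\wh X^{(n)}\cong W\#\wh X'^{(n)}\cong X'^{(n+k)}.
\]

For (b), the map $H_2(X)\to H_2(\wh X^{(n)})$ is injective because $Y$ is a homology sphere. Hence $\Sigma$ and $\Sigma'$ are homologous in $X$. The track of an isotopy from $\Sigma$ to $\Sigma'$ in $\wh X^{(n)}$ is compact and has measure zero, so it misses some ball. The complement of $\Sigma\cup\Sigma'$ is connected, so after an ambient isotopy supported in this complement, the track misses the ball used for the sum with $W$. Thus $\Sigma$ and $\Sigma'$ are isotopic in $W\#\wh X^{(n)}$. By Proposition~\ref{prop:exchange}(i), so are $\Psi(\Sigma)=\Sigma$ and $\Psi(\Sigma')$. Applying $\Psi^{-1}$ gives an isotopy from $\Sigma$ to $\Sigma'$ in $X^{(n+k)}$.

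For (c), the same injectivity shows that $f$ acts trivially on $H_2(X)$. The complement of $X$ in $\wh X^{(n)}$ is connected, so we may take the ball in the hypothesis to be the one used for the sum with $W$. Then $f$ is isotopic to the identity rel boundary on $W\#\wh X^{(n)}$. By Proposition~\ref{prop:exchange}(ii), so is $\Psi f\Psi^{-1}$, and hence so is $f$ on $X^{(n+k)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:corks}]
Here $W$ is a standard filling of rank $0$. Apply Theorem~\ref{thm:main}(a) with $X=W$ and $X'=W'$, both of which close up to $S^4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spheres}]
The boundary of $Z_K$ is $Y=S^3_{+1}(K)$, whose Heegaard genus is at most $t+1$. Let $D_0$ be a ribbon disk for $K$, and let $W$ be the result of surgering $Z_K$ along $S_{D_0}$. As in \cite[\S2.1]{hkm}, $W$ is the exterior of $D_0$ together with a 2-handle attached along a meridian.

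This gives a handle decomposition of $W$ with a 1-handle $x_i$ for each minimum of $D_0$. The 2-handles give the relator $x_1$, together with relators $x_j^{-1}ux_iu^{-1}$ indexed by the edges of a tree on the set of minima. Working outwards along the tree from $x_1$ trivializes this presentation by Andrews--Curtis moves. Homotopic links of circles in a 4-manifold are isotopic, so the handles of $W\times[0,1]$ cancel. Hence $W\times[0,1]\cong B^5$, and $W$ is a standard filling of rank $0$.

Conversely, $Z_K$ is obtained from the contractible manifold $W$ by surgery along a circle, and its intersection form is odd. So $Z_K\cong W\#\CP^2\#\overline{\CP}{}^2$ rel boundary, and $\wh{Z_K}\cong\CP^2\#\overline{\CP}{}^2$. Each $S_D$ has simply-connected complement in $Z_K$, because the exterior of $D$ has fundamental group normally generated by a meridian, and this meridian bounds the core of the $(-1)$-framed handle. Now apply Theorem~\ref{thm:main}(b).
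\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diffeos}]
Apply Proposition~\ref{prop:exchange} with $X=W$, so that $\wh X=S^4$. We may form all the connected sums in $W\#(S^4)^{(n)}$ inside a single ball of $S^4$ disjoint from $X$. The extension of $f$ is then supported in the complementary ball. Conjugating by $\Psi$ proves the first claim.

For the second, suppose that $f\cup\id$ is isotopic to the identity on $(S^4)^{(n)}$. Relative to a ball in $-W$, it is then isotopic either to the identity or to the Dehn twist along the boundary of that ball. The manifold $(S^4)^{(n)}$ has a circle action with a fixed surface, obtained by equivariant connected sum from the rotation of one factor of $\sxs$. This action rotates a frame at a fixed point through the generator of $\pi_1SO(4)$, so the Dehn twist is trivial relative to the ball. Theorem~\ref{thm:main}(c) now shows that $f$ is isotopic to the identity rel boundary on $W^{(n)}$.
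\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
Let $W$ be a standard filling of $Y$ of rank $k$. Suppose that $m$ stabilizations always suffice for closed manifolds. If $X$ and $X'$ are homeomorphic rel boundary, then $\wh X$ and $\wh X'$ are homeomorphic. By Theorem~\ref{thm:main}(a), $\max\{m,w(Y)\}+k$ stabilizations suffice for $X$ and $X'$.

Conversely, suppose that $m$ stabilizations always suffice for fillings of $Y$, and let $N$ and $N'$ be homeomorphic closed simply-connected 4-manifolds. Then $W\#N$ and $W\#N'$ are homeomorphic rel boundary, so they are diffeomorphic rel boundary after $m$ stabilizations. Capping off with $-W$ gives $N^{(m+k)}\cong N'^{(m+k)}$.
\end{proof}

\end{document}
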